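# Few paths in deterministic logspace, and linear systems without a sign problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** If at most $N$ walks start at a vertex $s$ of an $n$-vertex directed graph, we show that they can be counted, endpoint by endpoint, in deterministic space $O(\log(nN))$. Hence $\mathsf{ReachFewL}=\mathsf{ReachUL}=\mathsf L$. This proves a conjecture of Allender. It also places in $\mathsf L$ the language that Apers and Edenhofer proposed as the first natural candidate for separating quantum from classical logspace. We then show that every well-conditioned M-matrix can be inverted, and the smallest eigenvalue of every stoquastic matrix estimated, to inverse-polynomial precision in deterministic space $O(\log^{3/2}n)$.

## 1. Introduction

### Previous work

Ta-Shma [TS] showed that well-conditioned linear systems can be solved in quantum logspace, and the problem is complete for that model [FL, FR]. The best known classical bound is $O(\log^2 n)$ space.

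Le Gall [LG] showed that the quantum advantage disappears for Laplacian systems, which can be solved in randomized logspace (see also [DLT]). Deterministic algorithms using nearly logarithmic space followed [MRSV, AKM+], and OpenAI has recently announced $\mathsf L=\mathsf{BPL}$ [O].

These results concern random walks. They do not cover a well-conditioned matrix $I-P$ in which $P$ is nonnegative but not substochastic. The basic example is the adjacency matrix $P$ of an acyclic graph with polynomially many paths. Here $(I-P)^{-1}(u,v)$ is the number $N(u,v)$ of walks from $u$ to $v$, yet a random walk may reach $v$ only with exponentially small probability. The following is known about this case.

* The classes $\mathsf{ReachUL}$ and $\mathsf{ReachFewL}$ [BJLR] are defined by nondeterministic logspace machines with at most one, respectively polynomially many, computation paths from the start to each configuration. The subclasses $\mathsf{StrongUL}$ and $\mathsf{StrongFewL}$ impose the same bounds between all pairs of configurations.
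* Allender and Lange [AL] proved $\mathsf{ReachUL}\subseteq\mathsf{DSPACE}(\log^2n/\log\log n)$. Garvin, Stolee, Tewari and Vinodchandran [GSTV] proved $\mathsf{ReachFewL}=\mathsf{ReachUL}$.
* Allender [A] conjectured that space $O(\log n)$ suffices for reachability when $N(u,v)\le1$ for all $u,v$. He offered a prize for any improvement on [AL].
* Apers and Edenhofer [AE] proved that
$$\mathrm{STCON}_{\rm sf}=\{\langle G,s,s^*,1^k\rangle: N(u,v)\le k\text{ for all }u,v,\ \ N(s,s^*)\ge1\}$$
is in $\mathsf{BQL}$. They proposed it as the first natural candidate language for separating $\mathsf{BQL}$ from $\mathsf L$ and $\mathsf{BPL}$. They also asked whether quantum logspace can handle graphs in which only the walks from $s$ are few.
* Cheng and Wu [CW2] placed $\mathrm{STCON}_{\rm sf}$ in $\mathsf{SC}^2$. The recent preprint [B] also addresses these space bounds. I have seen only an excerpt of it and cannot quote its bounds. It lists even $\mathrm{STCON}_{\rm sf}\in\mathsf{StrongFewL}$ as open.

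### Results

**Theorem 1.** There is a deterministic algorithm that takes an $n$-vertex directed graph, a vertex $s$ and an integer $N\ge1$, and uses $O(\log(nN))$ space. It decides whether at most $N$ walks start at $s$. If so, it outputs $N(s,v)$ for every $v$.

Nothing is assumed about the part of the graph that is unreachable from $s$.

**Corollary 2.**

1. $\mathsf{ReachFewL}=\mathsf{ReachUL}=\mathsf{StrongFewL}=\mathsf{StrongUL}=\mathsf L$.
2. $\mathrm{STCON}_{\rm sf}\in\mathsf L$.
3. Let $P$ be a nonnegative integer matrix with spectral radius below $1$. If $(I-P)^{-1}$ has polynomially bounded entries, it can be computed exactly in logspace.

For matrices that are not integral we obtain the following.

**Theorem 3.** Let $P$ be a nonnegative rational matrix with spectral radius below $1$, and suppose that all entries of $(I-P)^{-1}$ are at most $\kappa$. Given $P,\kappa,\varepsilon$, these entries can be computed to additive error $\varepsilon$ in deterministic space $O(\log^{3/2}m)$, where $m$ bounds the input length, $\kappa$ and $1/\varepsilon$.

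**Corollary 4.** For $n\times n$ rational matrices of polynomial bit length, the following can be computed to additive error $1/\mathrm{poly}(n)$ in deterministic space $O(\log^{3/2}n)$.

1. The inverse of an M-matrix $M$ (nonpositive off-diagonal entries and $M^{-1}\ge0$) with $\|M\|_2\le1$ and $\|M^{-1}\|_2\le\mathrm{poly}(n)$.
2. The smallest eigenvalue of a stoquastic matrix $H$ (symmetric with nonpositive off-diagonal entries) with $\|H\|_2\le1$. This includes the spectral radius of an undirected graph.

I know of no earlier $o(\log^2n)$ bound for either problem. Without the sign restrictions both are complete for quantum logspace [FL, FR], and that general case remains open. I also do not know how to reduce the exponent $3/2$ to $1$. None of the proofs uses $\mathsf L=\mathsf{BPL}$.

### The idea

Pointer jumping shortens a path to a single edge in $O(\log n)$ rounds. If in-degrees and out-degrees stayed bounded, Reingold's method [R] would simulate each round with $O(1)$ extra bits. They do not stay bounded.

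We therefore give each vertex two weights, and jump only over vertices whose weighted degrees are small. A vertex that fails this test raises a weight, which can happen in only a small fraction of the rounds.

The weights assign each edge a *cost* $c$, and a vertex meets only $2^{O(c)}$ edges of cost $c$. Two devices pay for the $O(c)$ bits needed to follow such an edge:

* The edge is rebuilt from one edge that is $\Omega(c)$ rounds older, together with substantially cheaper edges.
* The weights are updated using an estimate that looks at expensive edges only as they were many rounds earlier.

Several ingredients have precedents. Controlling growth during contraction is familiar from undirected connectivity [Tr], and trading recursion depth against precision appears in [CW1]. Our equality test adapts the Behrend-type catalytic protocols of Pyne, Sheffield and Wang [PSW]. According to the account in [W], the proof in [O] also uses shortcutting and a catalytic equality gadget. Section 6 adapts the methods of Nisan [N] and Saks and Zhou [SZ].

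All logarithms are to base 2, and the empty walk counts as a walk.

## 2. The shortcutting process

In Sections 2–4, $G=(V,E_0)$ has $n$ vertices, all in-degrees and out-degrees are at most $2$, and $s\ne s^*$ are two vertices. Fix the constants
$$\Gamma=2^{100},\qquad \Delta=2^{5000},\qquad a=10003,$$
so that $2^a=8\Delta^2$. The process depends on a sequence of bits $b_t$. The algorithm will try all such sequences.

At time $t$ the process has an edge set $E_t$ and integer labels $r_t(v),q_t(v)$. Labels start at $0$ and increase by at most $1$ per step. Put
$$f_t(v)=\Gamma^{r_t(v)},\qquad p_t(v)=r_t(v)-q_t(v),\qquad c_t(u,v)=7+p_t(u)-p_t(v).$$
We call $c_t(u,v)$ the *cost* of $(u,v)$. The definitions give
$$|p_t|\le t,\qquad |p_{t+1}-p_t|\le1,\qquad |c_{t+1}-c_t|\le2,\qquad c_t(u,z)+c_t(z,v)=c_t(u,v)+7. \tag{1}$$

Each definition concerning out-edges has a *mirror image*, obtained by reversing all edges and exchanging $(r,\Gamma)$ with $(q,\Delta)$. Mirroring negates $p$ and preserves the costs of edges.

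**Rounded sums.** Consider a finite list of terms. Each term is zero or an integer power of two, and has a *rank* $c\ge0$. Assume that at most $\Gamma^c$ terms have rank $c$.

Call a power of two $\theta$ *reached* if the terms $\xi$ satisfying
$$\xi\ge \tfrac12\,\theta\,(2\Gamma)^{-\mathrm{rank}(\xi)}$$
add up to at least $\theta$. If $\theta$ is reached, so is $\theta/2$. The *rounded sum* is $4\theta^*$, where $\theta^*$ is the largest reached value. It is $0$ if all terms vanish.

The terms omitted at threshold $\theta$ total at most $\theta$. Since $2\theta^*$ is not reached, the true sum $\Sigma$ satisfies
$$\Sigma\le\text{rounded sum}\le4\Sigma. \tag{2}$$

**The estimate.** For an integer $y\ge0$, let $Z_t(u,y)$ be the rounded sum of the following terms. Terms (b) and (c) are absent when $t=0$.

* (a) For each $(u,v)\in E_t$ whose cost $c=c_t(u,v)$ satisfies $y<c\le y+a+2$: the term $f_t(v)$, of rank $c$.
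* (b) The term $\Gamma^2Z_{t-1}(u,y+a)$, of rank $0$.
* (c) For each $(u,z)\in E_{t-1}$ with $c=c_{t-1}(u,z)\le y+a$: the term $\Gamma^2Z_{t-1}(z,y+a-c)$, of rank $c$.

Lemma 5 shows inductively that these ranks meet the assumptions above.

**Updating labels.** The vertex $u$ is *out-active* at time $t$ if $Z_t(u,0)\ge\Gamma f_t(u)$. In that case $r_{t+1}(u)=r_t(u)+1$. Otherwise $r_{t+1}(u)=r_t(u)$. *In-activity* and the update of $q$ are the mirror images.

**Updating edges.** For even $t$, let $J_t=\emptyset$. For odd $t$, let $J_t$ consist of the vertices other than $s,s^*$ that are neither out-active nor in-active at either of the times $t-1$ and $t$. An edge $(u,z)\in E_t$ *jumps* if
$$z\in J_t\quad\text{and}\quad(u\in J_t\ \text{ or }\ b_t=1).$$
The set $E_{t+1}$ consists of the edges of $E_t$ that do not jump, together with all pairs $(u,v)$ such that some edge $(u,z)$ jumps and $(z,v)\in E_t$.

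Every edge of $E_t$ represents a walk in $G$. Lemmas 5 and 6 use only the following property of the edge update. It is unchanged by mirroring, so both lemmas also hold in mirror image.

> (★) Each edge $(u,v)\in E_{t+1}$ either lies in $E_t$, or satisfies $(u,z),(z,v)\in E_t$ for some $z\in J_t$.

## 3. Analysis of the process

Define the weighted out-degree and its tail by
$$W_t(u)=\sum_{(u,v)\in E_t}f_t(v),\qquad T_t(u,y)=\sum_{(u,v)\in E_t,\ c_t(u,v)>y}f_t(v).$$

**Lemma 5.** The following statements and their mirror images hold for all $t$.

1. $W_t(u)\le\Gamma^3f_t(u)$.
2. Every edge $(u,v)\in E_t$ has cost $c\ge1$ and satisfies $-3\le r_t(u)-r_t(v)\le c-4$. A vertex has at most $\Gamma^{c-1}$ out-edges of cost $c$.
3. $T_t(u,y)\le Z_t(u,y)$. In particular, if $u$ is not out-active at time $t$, then $W_t(u)\le\frac\Gamma2 f_t(u)$.

*Proof.* Assume all the statements at times before $t$. For $\tau<t$, define the *offspring weight* of an edge $(u,z)\in E_\tau$ as
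$$f_{\tau+1}(z)+\mathbf 1[z\in J_\tau]\sum_{(z,v)\in E_\tau}f_{\tau+1}(v).$$
By (★), $W_{\tau+1}(u)$ is at most the total offspring weight of the out-edges of $u$.

If $z\notin J_\tau$, the offspring weight is at most $\Gamma f_\tau(z)$. If $z\in J_\tau$, statement 3 bounds it by $(1+\Gamma^2/2)f_\tau(z)\le\Gamma^2f_\tau(z)$.

*Statement 1.* A step from an even time multiplies $W(u)$ by at most $\Gamma$, and a step from an odd time by at most $\Gamma^2$.

Two steps starting at an even time $\tau$ also multiply it by at most $\Gamma^2$. Indeed, $E_{\tau+1}=E_\tau$, and $z\in J_{\tau+1}$ implies $f_{\tau+1}(z)=f_\tau(z)$. So whether or not $z\in J_{\tau+1}$, the offspring weight of $(u,z)\in E_{\tau+1}$ is at most $\Gamma^2f_\tau(z)$. It follows that
$$W_t(u)\le\Gamma^{t-\tau+1}W_\tau(u)\qquad(\tau\le t).$$

Let $\tau<t$ be the last time at which $u$ was not out-active. Then $W_\tau(u)\le\Gamma f_\tau(u)$ and $f_t(u)=\Gamma^{t-\tau-1}f_\tau(u)$, which gives the claim. If there is no such time, use $W_0(u)\le2$ and $f_t(u)=\Gamma^t$.

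*Statement 2.* By statement 1 and its mirror image, both $r_t(u)-r_t(v)$ and $q_t(v)-q_t(u)$ are at least $-3$. Their sum is $c-7$. Thus $c\ge1$ and $r_t(u)-r_t(v)\le c-4$. Each out-edge of cost $c$ therefore contributes at least $\Gamma^{4-c}f_t(u)$ to $W_t(u)$, so there are at most $\Gamma^{c-1}$ of them.

*Statement 3.* By statement 2, the list defining $Z_t(u,y)$ has at most $\Gamma^c$ terms of rank $c$, so (2) applies. The terms (a) account for the edges of cost at most $y+a+2$. At time $0$ every cost is $7$, so there are no other edges.

For $t>0$, consider $(u,v)\in E_t$ of cost greater than $y+a+2$. By (★) it comes from an edge $(u,z)\in E_{t-1}$, either unchanged or extended by an edge $(z,v)$. Let $c=c_{t-1}(u,z)$.

* Suppose $c>y+a$. By (1), this covers every unchanged edge. The offspring bound shows that all such edges together contribute at most $\Gamma^2T_{t-1}(u,y+a)$.
* Suppose $c\le y+a$. Then the edge was extended, and (1) gives $c_{t-1}(z,v)>y+a-c$. For each $z$, these edges contribute at most $\Gamma\,T_{t-1}(z,y+a-c)$.

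By induction, the terms (b) and (c) bound these two contributions. Finally, $W_t(u)=T_t(u,0)$, and $Z_t(u,0)$ is zero or a power of two. This gives the last assertion. ∎

The next lemma shows that the estimate is not too pessimistic. Its losses are absorbed by the factor $2^{p}$, which decreases exponentially along expensive edges.

**Lemma 6.** Let $D\ge1$. Let $H_t:V\to[1,\infty]$ be nondecreasing in $t$ and satisfy
$$\sum_{(u,v)\in E_t}H_t(v)\le D\,H_t(u)\qquad\text{for all }t,u.$$
Then $f_t(u)\le(2^{11}D)^tH_t(u)$. The mirror image also holds.

*Proof.* Put $\Lambda=2^{10}D$ and $U_t(u)=\Lambda^t\,2^{p_t(u)}H_t(u)$. By (1), $U_{t+1}\ge(\Lambda/2)U_t$. We prove by induction that
$$f_t(u)\le U_t(u),\qquad Z_t(u,y)\le2^9D\,2^{-y}U_t(u). \tag{3}$$
The lemma then follows from $p_t\le t$.

The first inequality is clear at time $0$. For $t>0$, either $f_t(u)=f_{t-1}(u)\le U_t(u)$, or $u$ was out-active and
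$$f_t(u)=\Gamma f_{t-1}(u)\le Z_{t-1}(u,0)\le2^9D\,U_{t-1}(u)\le U_t(u).$$

For the second inequality, an edge in (a) has $p_t(v)\le p_t(u)+6-y$. So the terms (a) sum to at most $2^6D\,2^{-y}U_t(u)$.

An edge in (c) has $p_{t-1}(z)-(y+a-c)=p_{t-1}(u)+7-y-a$. So the terms (b) and (c) sum to at most
$$\Gamma^2\,2^{-a}\cdot2^9D\,2^{-y}\,(1+2^7D)\,U_{t-1}(u)\ \le\ 2^6D\,2^{-y}U_t(u).$$
Here we used $\Gamma^22^{-a}\le1/8$, which also holds with $\Delta$ in place of $\Gamma$. Adding the two bounds and applying (2) proves (3). ∎

**Lemma 7.** Suppose that at most $N$ walks start at $s$ in $G$. Then every vertex $v$ reachable from $s$ satisfies
$$r_t(v)+q_t(v)\le \frac t5+\frac{\log(2nN)}{100}.$$

*Proof.* Let $F(u)\in[1,\infty]$ be the number of walks in $G$ starting at $u$. We have $\sum_{(u,v)\in E_t}F(v)\le F(u)$ at time $0$. Replacing an edge $(u,z)$ by edges to the out-neighbours of $z$ preserves this inequality, so it holds at all times. Apply Lemma 6 with $H_t=F$ and $D=1$. Since $F(v)\le N$,
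$$100\,r_t(v)\le11t+\log N.$$

We have no promise about incoming walks, so for $q$ we construct a suitable function. Regard $E_t$ as a $0/1$ matrix and $f_t$ as a column vector. Define row vectors by $B_{-1}=(1,\dots,1)$ and
$$B_t=B_{t-1}\sum_{j\ge0}\Big(\frac{E_t}{2\Gamma^3}\Big)^j .$$
Lemma 5 gives $E_tf_t\le\Gamma^3f_t$. Hence the series converges and $B_tf_t\le2B_{t-1}f_t$. Since $f_0=1$ and $f_t\le\Gamma f_{t-1}$, we get
$$B_t(v)\le B_tf_t\le2n(2\Gamma)^t.$$
Also $B_t\ge B_{t-1}$ and $B_tE_t\le2\Gamma^3B_t$. The mirror image of Lemma 6, with $D=2\Gamma^3=2^{301}$, now gives
$$5000\,q_t(v)\le(11+301+101)\,t+\log(2n).$$
The two bounds imply the claim, because $11/100+413/5000<1/5$. ∎

**Lemma 8.** Suppose that at most $N$ walks start at $s$, and that $s^*$ is reachable from $s$. Let $R=4\lceil\log(2nN)\rceil$. Then $(s,s^*)\in E_R$ for some choice of $b_0,\dots,b_{R-1}$.

*Proof.* Start with a simple path from $s$ to $s^*$ in $G$. Given the path in $E_t$, obtain a path in $E_{t+1}$ by following it from $s$ and skipping the next vertex whenever the current edge jumps. Let
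$$\Phi_t=\sum_{v\text{ interior to the path at time }t}2^{-r_t(v)-q_t(v)}.$$

Let $t$ be even. The set $J_{t+1}$ does not depend on $b_{t+1}$. An interior vertex outside $J_{t+1}$ increases a label between times $t$ and $t+2$, so its contribution at least halves.

Vertices outside $J_{t+1}$ are never skipped. Consider a maximal run of path vertices in $J_{t+1}$. The choice $b_{t+1}=1$ skips the first, third, fifth, … vertices of the run, and $b_{t+1}=0$ skips the others. So one of the two choices removes at least half of the total contribution of $J_{t+1}$. With that choice, $\Phi_{t+2}\le\Phi_t/2$.

Thus $\Phi_R\le n2^{-R/2}$. If an interior vertex remained, Lemma 7 would give
$$\frac R2-\log n\le\frac R5+\frac{\log(2nN)}{100},$$
which contradicts the choice of $R$. ∎

## 4. Simulating the process in logarithmic space

**Proposition 9.** For any $G$ as above and any bits $b_t$, the out-neighbours of $s$ in $E_R$ can be listed in space $O(\log(nN))$.

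### The machine

Choose $\ell=\Theta(\log(nN))$, with $\ell\ge3$, large enough that all vertex names and all label expressions compared below can be encoded in $\ell$ bits. The machine has a stack and the following global storage, of total size $O(\ell)$:

* the name of one *current vertex*, and the bits $b_t$;
* two registers $w$ and $X$, on which every procedure works correctly whatever their initial contents, and which it restores;
* scratch space, which holds nothing across a recursive call.

We define three procedures.

* **Label**$(t)$ writes the labels $r_t,q_t$ of the current vertex into scratch space.
* **Active**$(t)$ reports whether the current vertex is out-active at time $t$, and whether it is in-active.
* **Move**$(t,c)$ follows an edge of cost $c$ in $E_t$. The out-edges of cost $c$ at each vertex are numbered consecutively, and so are the in-edges. These numbers, called *ports*, have $O(c)$ bits by Lemma 5. Given a direction and a port, Move either reports that no such edge exists, or moves the current vertex along the edge and returns the port leading back.

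A stack frame does not store the time $t$ itself, only the difference from its caller's time. The arguments $y$ and $j$ used below are stored in the same way. Their actual values are recomputed from the stack, in scratch space, when needed.

### Testing equality with constantly many bits

A *visit* walks from the current vertex by calls to Move, produces an $\ell$-bit number in scratch space, uses it, and walks back. The number may be a vertex name or an expression in the labels.

**Lemma 10.** Whether two visits produce the same number can be decided with $O(1)$ repetitions of the visits and $O(1)$ additional stack bits.

*Proof.* Write each number as a vector of $k=\lceil\ell/\log\ell\rceil$ digits in base $\ell$, and let $\delta\in\mathbb Z^k$ be the difference of the two vectors. The register $w$ holds an element of $(\mathbb Z/\ell^4)^k$, which takes $O(\ell)$ bits. Two visits can add $\delta$ or $-\delta$ to $w$.

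Let $\nu(w)=\sum_iw_i^2\bmod\ell^4$. Then
$$\nu(w+\delta)+\nu(w-\delta)-2\nu(w)\equiv2\|\delta\|_2^2\pmod{\ell^4},$$
and $0\le2\|\delta\|_2^2<\ell^4$. Hence $\delta=0$ if and only if $\nu(w+\delta)=\nu(w)=\nu(w-\delta)$.

It suffices to compare each of the four base-$\ell$ digits $\nu_i$ of $\nu$. The register $X$ is a table of $\ell$ bits. To compare $\nu_i(w)$ with $\nu_i(w+\delta)$, do the following, always using the present value of $w$.

1. Remember the bit $X[\nu_i(w)]$.
2. Add $\delta$ to $w$, flip $X[\nu_i(w)]$, and subtract $\delta$ from $w$.
3. Read $X[\nu_i(w)]$ again. It has changed exactly when the two digits agree.
4. Repeat step 2 to restore $X$.

Treat $-\delta$ in the same way. Recursive calls made during the visits restore $w$ and $X$, so they do not interfere. ∎

### The procedure Label

Label$(0)$ returns zeros and needs no stack. For $t>0$, call Active$(t-1)$ and keep its two bits. Then call Label$(t-1)$ and add the bits to the result. The frame has $O(1)$ bits.

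### The procedure Move

At time $0$, Move reads the input graph. Let $t\ge1$. Every cost is at most $2t+7\le9t$, so we may assume $c\le9t$. Put $d=\lceil c/18\rceil\le t$.

A *certificate* for $e\in E_t$ is a sequence $e_{t-d},\dots,e_t=e$ with $e_\tau\in E_\tau$. Each $e_{\tau+1}$ must be produced by the update rule either from $e_\tau$ alone, or from $e_\tau$ and one *side edge* of $E_\tau$ placed before or after it. We call $e_{t-d}$ the *core*.

The core and the side edges are the *pieces* of the certificate. They form a walk between the endpoints of $e$. The cost of each piece is measured at its own time. The certificate is *short* if

* the pieces have total cost at most $c+9d$, and
* each side edge has cost at most $(c+9d)/2$, which is at most $3c/4+5$.

Every edge of cost $c$ has a short certificate. To find one, undo $d$ steps of the process. Whenever the present edge splits into two, continue with the costlier part and make the other part a side edge. By (1), each step increases the total cost by at most $9$, and both conditions follow.

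A *route* describes a short certificate from one endpoint. It lists which of the three cases occurs at each step, and the cost and port of each piece. A route has $O(c)$ bits.

We can check a proposed route using $O(c)$ bits of frame. Walk along the pieces by recursive calls to Move, keeping the return ports. Check the jump conditions at their endpoints, using Active at times before $t$. Check that the resulting edge has cost $c$, using Label$(t)$ and Lemma 10. Return to the starting vertex whether or not the checks succeed.

Call a valid route *first* if no lexicographically smaller valid route, from the same vertex and in the same direction, has the same endpoint. Lemma 10 decides this. First routes correspond bijectively to the edges of cost $c$, and their order defines the ports.

To follow port $i$, find the $i$-th first route and walk along it. The return ports give a valid route in the opposite direction. Find the first route with the same endpoint as this reverse route, and return its number.

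At any moment we hold a constant number of routes and counters, so the frame has $O(c)$ bits.

### The procedure Active

We describe out-activity. In-activity is the mirror image. The auxiliary procedure **Test**$(\tau,y,j)$, run at a vertex $u$, decides whether
$$Z_\tau(u,y)\ge2^jf_\tau(u).$$
Active$(t)$ calls Test$(t,0,\log\Gamma)$.

Test must decide whether $\theta=2^{j-2}f_\tau(u)$ is reached. It processes the terms in order of increasing rank $c$, listing the edges with Move. It compares each term of rank $c$ with the $O(c+1)$ powers of two between $\frac12\theta(2\Gamma)^{-c}$ and $\theta$. This either determines the term, shows that it is omitted, or shows that it reaches $\theta$ on its own. The comparisons are made as follows.

* For a term (a), it suffices to know $r_\tau(u)-r_\tau(v)$. By Lemma 5 there are $O(c)$ possible values. Try each one using Lemma 10.
* For a term (c), first find $\rho=r_\tau(u)-r_{\tau-1}(z)\in[-3,c-3]$ in the same way. To compare the term with $2^{-i}\theta$, move to $z$, call
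$$\text{Test}\big(\tau-1,\ \ y+a-c,\ \ j-2-i+(\rho-2)\log\Gamma\big),$$
and move back.
* The term (b) is handled like (c), with $z=u$, $c=0$ and $\rho\in\{0,1\}$.

Stop as soon as the running sum reaches $\theta$. Until then, while rank $c$ is being processed, the sum is a multiple of $\frac12\theta(2\Gamma)^{-c}$ smaller than $\theta$. The arguments of a recursive call differ from the caller's by $O(c+1)$. So *while Test is processing rank $c$, its frame has $O(c+1)$ bits.*

Now consider $k+1$ nested Test frames belonging to one call of Active$(t)$. Their times are $t,\dots,t-k$. Let their second arguments be $y_0=0,y_1,\dots,y_k$, and suppose they are processing ranks $c_0,\dots,c_k$. We have $y_{i+1}=y_i+a-c_i$ and $c_k\le y_k+a+2$. Therefore
$$c_0+\dots+c_k\le(a+2)(k+1). \tag{4}$$
These frames together occupy $O(k+1)$ bits.

### The size of the stack

Choose a constant $K$ such that a Label frame has at most $K$ bits, a Move$(t,c)$ frame has at most $Kc$ bits, and an Active frame together with $k+1$ nested Test frames has at most $K(k+1)$ bits. Set
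$$\beta=4K,\qquad\alpha=2\big(K+\beta(a+2)\big).$$
We claim the following bounds on the stack used, including all recursive calls:
$$\text{Label}(t):\ \alpha t,\qquad \text{Move}(t,c):\ \alpha t+\beta c,\qquad \text{Active}(t):\ \alpha t+\alpha/2 .$$
We prove them by induction on $t$, in this order for each $t$. The same induction gives termination and correctness. The first two bounds are immediate at $t=0$.

*Label* uses at most $K+\alpha(t-1)+\alpha/2\le\alpha t$ bits.

*Move* makes three kinds of call.

* A call to Label$(t)$, or to Active at an earlier time, gives a total of at most $Kc+\alpha t$.
* A call for a side edge gives at most $Kc+\alpha(t-1)+\beta(3c/4+5)$. This is at most $\alpha t+\beta c$, because $\beta=4K$ and $\alpha\ge5\beta$.
* A call for the core gives at most $Kc+\alpha(t-d)+\beta(c+9d)$. This is at most $\alpha t+\beta c$, because $c\le18d$ and $\alpha\ge18K+9\beta$.

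*Active*, when it has $k+1$ Test frames, calls Label and Move only at times at most $t-k$. By (4), the costs in these calls are at most $(a+2)(k+1)$. The total is at most
$$K(k+1)+\alpha(t-k)+\beta(a+2)(k+1)=\alpha(t-k)+\frac\alpha2(k+1)\le\alpha t+\frac\alpha2 .$$

This proves the claim. Running Move$(R,c)$ from $s$, for all $c\le9R$ and all ports, takes $O(R+\ell)$ space. Proposition 9 follows. ∎

## 5. Proofs of Theorem 1 and Corollary 2

**Reachability.** First assume that at most $N$ walks start at $s$. Number the vertices $1,\dots,n$. To reduce the degrees, attach to every vertex $u$ two paths
$$u\to u^+_1\to\dots\to u^+_n,\qquad u^-_1\to\dots\to u^-_n\to u,$$
and replace each edge $(u,v)$ by $(u^+_v,v^-_u)$. All in-degrees and out-degrees are now at most $2$. There are $O(n^2)$ vertices and $O(n^2N)$ walks from $s$.

Try all bit sequences, and accept if $(s,s^*)\in E_R$ for one of them. This is correct by Lemma 8 and because edges of $E_R$ represent walks. It uses $O(\log(nN))$ space by Proposition 9.

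**Counting.** We use modular hashing, as in [GSTV]. Every walk from $s$ has length below $n$, since no cycle is reachable. Encode a walk as the integer whose base-$(n+1)$ digits are its vertices after $s$. The product of all pairwise differences of these codes has at most $N^2n\log(n+1)$ prime factors. So the codes are distinct modulo some prime $\pi\le(nN)^{O(1)}$.

For each modulus $\pi$ up to this bound, form the graph on $V\times\mathbb Z_\pi$ with edges
$$(u,x)\to\big(v,(n+1)x+v\big)\qquad\text{for each edge }(u,v).$$
Its walks from $(s,0)$ correspond bijectively to walks from $s$, so the reachability algorithm applies. The number of reachable vertices of the form $(v,x)$ is at most $N(s,v)$, with equality for a good $\pi$. Output the maximum over $\pi$.

**Removing the assumption.** If at most $N$ walks from $s$ have length at most $i$, then at most $(n+1)N$ have length at most $i+1$. We can count the latter in the graph unrolled into layers $0,\dots,i+1$. Do this for $i=0,1,\dots,n-1$. Reject if the count ever exceeds $N$, or if there is a walk of length $n$. Otherwise the assumption holds. This proves Theorem 1. ∎

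For Corollary 2(1), apply Theorem 1 to the configuration graph. For (2), apply it from every vertex with $N=nk$. For (3), represent the entry $P(u,v)$ by that many disjoint paths of length two. ∎

## 6. Nonnegative matrices

The notation in this section is independent of that in Sections 2–5. We use the fact that integer arithmetic, including division, is in logspace [HAB].

### Reduction to powering

Let $P$ be the $n\times n$ matrix of Theorem 3. Choose $k=\Theta(\sqrt{\log m})$ so that $T=2^{k^2}$ exceeds a sufficiently large fixed power of $m$. Put $K=2^k$, so that $T=K^k$. Let
$$B=\begin{pmatrix}P&I\\0&(1-T^{-3})I\end{pmatrix}.$$
The upper right block of the $T$-th power $B^T$ is $\sum_{j<T}(1-T^{-3})^{T-1-j}P^j$.

The vector $x=(I-P)^{-1}\mathbf 1$ has entries in $[1,n\kappa]$ and satisfies $Px=x-\mathbf 1\le(1-\frac1{n\kappa})x$. Hence this block differs from $(I-P)^{-1}$ by at most $\kappa T^{-2}+n\kappa e^{-T/(n\kappa)}\le\varepsilon/2$ in each entry. It remains to approximate $B^T$.

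Let $\psi$ be the column vector of row sums of $(I-B)^{-1}$, and $\varphi$ the row vector of its column sums. These vectors are used only in the analysis. Their entries lie in $[1,T^4]$, and $B\psi\le\psi$ and $\varphi B\le\varphi$.

Let $\|X\|$ be the least $\lambda$ such that $|X|\psi\le\lambda\psi$ and $\varphi|X|\le\lambda\varphi$. This norm is submultiplicative, and $\|B\|\le1$. Since $2n\le T$,
$$T^{-4}\|X\|_{\max}\le\|X\|\le T^5\|X\|_{\max}.$$
Call a matrix $C$ *admissible* if $C\ge0$ and $\|C\|\le1$.

### Taking a $K$-th power in logspace

**Lemma 11.** There is an $O(\log T)$-space algorithm with the following property. It has read-only access to a matrix $C$ and a seed $h$ of $O(k\log T)$ bits, and outputs a matrix $\mathcal A(C,h)$ with $O(\log T)$-bit entries. For every admissible $C$,
$$\Pr_h\big[\|\mathcal A(C,h)-C^K\|_{\max}>T^{-60}\big]\le\frac1{10k}.$$

*Proof.* We replace the weights by a graph with few walks.

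*Construction.* Let $M=T^{200}$ and $\Omega=[2n]\times\mathbb Z_M$. The graph $G_0$ has two layers, each a copy of $\Omega$. For all $u,v$ and each integer $0\le j<\lfloor MC(u,v)\rfloor$, it has the edge
$$(u,\,j)\to(v,\,j+\lfloor j/M\rfloor),$$
with second coordinates taken modulo $M$. Admissible matrices have entries at most $T^4$, and the algorithm outputs zero if $C$ violates this bound. So these edges are distinct and all degrees are at most $T^5$.

The seed describes $k$ independent functions $h_1,\dots,h_k:\Omega\to\mathbb Z_M$, each drawn from a pairwise independent family. The graph $G_{i+1}$ consists of two copies of $G_i$ in series. Each vertex $(z,x)$ in the last layer of the first copy has one edge to $(z,h_{i+1}(z,x))$ in the first layer of the second.

Let $U_i(a,b)$ count the walks in $G_i$ from $a$ in the first layer to $b$ in the last. Let $\nu_i(a)$ count all walks in $G_i$ starting at $a$. For a matrix $U$ indexed by $\Omega$, write
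$$\bar U(u,v)=\frac1M\sum_{x,x'}U\big((u,x),(v,x')\big).$$
For a function on $\Omega$, a bar denotes the average over the second coordinate.

The algorithm applies Theorem 1 to $G_k$, from every first-layer vertex, with $N=MT^{12}$. It outputs $\bar U_k$, or zero if the walk bound fails. The graph $G_k$ has $\mathrm{poly}(T)$ vertices and its edges are computable in $O(\log T)$ space, so the space bound holds.

*Four quantities.* Extend $\varphi$ and $\psi$ to $\Omega$ by ignoring the second coordinate. Drop the subscript $i$, and put $\alpha=\varphi U$ and $\beta=U\psi$. Let $Q$ be the bar of the entrywise square of $U$. Since $U$ has nonnegative integer entries, $Q\ge\bar U$. Define
$$S=\sum_z\big(\varphi(z)\overline{\beta^2}(z)+\psi(z)\overline{\alpha^2}(z)\big),\qquad Y=\varphi(Q-\bar U)\psi,$$
$$F=\varphi\bar\nu,\qquad e=\|\bar U-C^{2^i}\|.$$
Initially $S\le T^{24}$, $Y=0$, $F\le T^{11}$ and $e\le T^5/M$.

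Fix $h_1,\dots,h_i$ and suppose that $\|Q\|\le2$. Use primes for the quantities at level $i+1$. We claim that, over the choice of $h_{i+1}$,
$$\mathbb E S'\le6S,\quad\ \mathbb E Y'\le4Y+\frac{S^2}M,\quad\ \mathbb E F'\le3F,\quad\ \mathbb E\|\bar U'-\bar U^2\|\le\frac{T^7S}{\sqrt M}. \tag{5}$$

For $c=(z,x)$, write $h(c)=(z,h_{i+1}(c))$ and $z_c=z$. By pairwise independence, any sum $\sum_c\lambda(c)\,g(h(c))$ has
$$\text{mean }\ \sum_c\lambda(c)\,\bar g(z_c)\qquad\text{and variance at most }\ \sum_c\lambda(c)^2\,\overline{g^2}(z_c).$$
Note also that $\bar\beta=\bar U\psi\le2\psi$ and $\bar\alpha=\varphi\bar U\le2\varphi$.

*The bound on $S'$.* The sum $\beta'(a)=\sum_cU(a,c)\beta(h(c))$ has mean at most $2\beta(a)$. Its variances, summed with weights $\varphi(a)/M$, total at most
$$\sum_z(\varphi Q)(z)\,\overline{\beta^2}(z)\le2\sum_z\varphi(z)\overline{\beta^2}(z).$$
Likewise, $\alpha'(b)=\sum_c\alpha(c)U(h(c),b)$ has mean at most $2\alpha(b)$. Its variances, summed with weights $\psi(b)/M$, total at most
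$$\sum_z\overline{\alpha^2}(z)\,(Q\psi)(z)\le2\sum_z\psi(z)\overline{\alpha^2}(z).$$
So the squared means contribute at most $4S$ and the variances at most $2S$.

*The bound on $Y'$.* The sum $U'(a,b)=\sum_cU(a,c)U(h(c),b)$ has mean at most $\beta(a)\alpha(b)/M$. The bar of the matrix of means is $\bar U^2$, and the bar of the matrix of variances is at most $Q^2$. Therefore
$$\mathbb E Y'\le\varphi(Q^2-\bar U^2)\psi+S^2/M.$$
The identity $Q^2-\bar U^2=(Q-\bar U)Q+\bar U(Q-\bar U)$ bounds the first term by $4Y$.

*The bound on $F'$.* We have $\nu'(a)=\nu(a)+\sum_cU(a,c)\nu(h(c))$. Hence $\mathbb E F'=F+\varphi\bar U\bar\nu\le3F$.

*The last bound.* The entry $\bar U'(u,v)$ has the form $\frac1M\sum_c\lambda(c)g(h(c))$, with $0\le\lambda\le\alpha$ and $0\le g\le\beta$. Its mean is $\bar U^2(u,v)$ and its variance is at most $S^2/M$. Summing over the at most $T^2$ entries completes the proof of (5).

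*Conclusion.* By Markov's inequality, with probability at least $1-1/(10k^2)$, all four random variables in (5) are at most $40k^2$ times the stated bounds. Also $e'\le3e+\|\bar U'-\bar U^2\|$. For large $k$ we have $(240k^2)^k\le T$. So, as long as these events keep occurring,
$$S\le T^{25},\qquad Y\le T^{51}/M,\qquad F\le T^{12},\qquad e\le T^{34}/\sqrt M=T^{-66}.$$
These bounds give $\|Q\|\le1+e+T^5Y\le2$, so the induction continues.

All $k$ levels succeed with probability at least $1-1/(10k)$. In that case $\nu_k(a)\le MF\le N$ for every $a$, and $\|\bar U_k-C^K\|_{\max}\le T^4e\le T^{-60}$. ∎

### Proof of Theorem 3

We reuse one seed for $k$ stages, by the random rounding of Saks and Zhou [SZ]. Let $\delta=T^{-20}$. Choose $\sigma_1,\dots,\sigma_k$ independently and uniformly among the multiples of $T^{-40}$ in $[0,\delta)$. Define
$$\mathrm{rd}_j(x)=\delta\,\big\lfloor\max(0,x-\sigma_j)/\delta\big\rfloor,$$
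applied entrywise to matrices. Starting from $C_0=\tilde C_0=B$, define an ideal and a computed sequence by
$$C_j=\mathrm{rd}_j(C_{j-1}^K),\qquad \tilde C_j=\mathrm{rd}_j\big(\mathcal A(\tilde C_{j-1},h)\big).$$

Rounding decreases each nonnegative entry by between $0$ and $2\delta$. So every $C_j$ is admissible, and
$$\|C_j-B^{K^j}\|\le K\,\|C_{j-1}-B^{K^{j-1}}\|+2T^5\delta .$$
It follows that $\|C_k-B^T\|_{\max}\le2T^{10}\delta\le\varepsilon/2$.

The ideal sequence does not depend on $h$. Thus, with probability at least $9/10$, the approximation in Lemma 11 succeeds for all of $C_0,\dots,C_{k-1}$.

Moreover, $C_{j-1}$ does not depend on $\sigma_j$. For a given entry $x$ of $C_{j-1}^K$, the number $x-\sigma_j$ is within $T^{-60}$ of a multiple of $\delta$ with probability at most $T^{-20}$. There are at most $kT^2$ entries to consider.

If none of these failures occurs, induction gives $\tilde C_j=C_j$ for all $j$. This happens with probability greater than $3/4$.

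The seed and the shifts take $O(k\log T)$ bits. Composing the $k$ stages, with entries recomputed on demand, takes $O(k\log T)$ space. Enumerate all seeds and shifts, and output the median value of the required entry of $\tilde C_k$. The total space is $O(k^3)=O(\log^{3/2}m)$. ∎

### Proof of Corollary 4

For (1), put $P=I-M\ge0$. The positive vector $x=M^{-1}\mathbf 1$ satisfies $Px=x-\mathbf 1<x$, so $P$ has spectral radius below $1$. Apply Theorem 3.

For (2), let $\varepsilon\le1$ be the required error. The matrix $A=I-H$ is nonnegative and positive semidefinite, and we need its largest eigenvalue $\lambda^*\in[0,2]$. For $\lambda>\lambda^*$,
$$\frac1{\lambda-\lambda^*}\le\operatorname{tr}(\lambda I-A)^{-1}\le\frac n{\lambda-\lambda^*}.$$
Start at $\lambda=3$ and decrease $\lambda$ in steps of $\varepsilon/(6n)$. At each value, estimate the trace to within $1$ by applying Theorem 3 to $A/\lambda$. Stop when the estimate is at least $2n/\varepsilon$.

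If we do not stop, then $\lambda-\lambda^*>\varepsilon/(3n)$. So the next value exceeds $\lambda^*$ by at least $\varepsilon/(6n)$, and Theorem 3 applies to it with $\kappa=18n/\varepsilon$. When we stop, $0<\lambda-\lambda^*\le\varepsilon$, and we output $1-\lambda$. ∎
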